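\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,mathrsfs}
\usepackage[unicode]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{exa}[thm]{\bf Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spm}{Spm}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\def\rig{\mathrm{rig}}
\def\la{\mathrm{la}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{{\mathscr{F}\!\ell}}
\newcommand{\cO}{\mathcal{O}}
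\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\km}{\mathfrak{m}}

\begin{document}

\title{A converse to Gouv\^ea's conjecture in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke eigenvalues of a $p$-adic eigenform on a definite unitary group of any rank come from an overconvergent eigenform of weight $\kappa$ exactly when the Hodge-Tate-Sen weights and the central character are those prescribed by $\kappa$. Nothing else is assumed about the Galois representation. This follows from an existence theorem for highest weight vectors in Hecke eigenspaces, which holds for every quasi-split $p$-adic group and does not use a $p$-adic local Langlands correspondence.
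\end{abstract}

\maketitle

\section{Introduction}
Overconvergent forms are singled out among $p$-adic automorphic forms by an analytic condition, and one would like to recognize them from their Galois representations. Gouv\^ea \cite{Gou94} conjectured that an overconvergent modular eigenform of weight $k$ has Hodge-Tate-Sen weights $0,k-1$. He also guessed that the converse holds, cf.\ \cite[\S 3]{Pan26}. The conjecture is now a theorem \cite{Pan22,Howe,Pan25}. The proof in \cite{Pan25} rests on the fact that the Hecke action on overconvergent forms is locally analytic. Starting from the same fact, we prove the converse for definite unitary groups in any number of variables, split above $p$. Our conventions are recalled in Section \ref{sec:unitary}.

\begin{thm}[Corollary \ref{cor:main}]\label{thm:intro}
Let $x$ be the system of Hecke eigenvalues of a $p$-adic eigenform on a definite unitary group in $n\geq2$ variables, and let $\rho_x$ be its Galois representation. For a $p$-adic weight $\kappa$ with derivative $(\mu_{\tau,i})$, the following are equivalent.
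\begin{enumerate}
\item There is an overconvergent eigenform of weight $\kappa$ with eigenvalues $x$.
\item $\kappa$ extends the central character of $x$, and for every embedding $\tau$ the $\tau$-Hodge-Tate-Sen weights of $\rho_x$ are $\mu_{\tau,i}+n-i$, $i=1,\ldots,n$.
\end{enumerate}
When they hold, the eigenform can be chosen in the kernel of $U_p$.
\end{thm}

That (1) implies (2) follows from the work of Dospinescu-Pa\v{s}k\=unas-Schraen \cite{DPS} and Pa\v{s}k\=unas-Quast \cite{PQ}. The new part is the converse. The closest earlier result is due to Pan \cite[Theorem 6.4.11]{Pan22}. It treats $\GL_2/\Q$, for Galois representations which are irreducible at $p$ and satisfy a mild residual hypothesis. Its proof uses Colmez's Kirillov model \cite{Col10}, and so depends on the $p$-adic local Langlands correspondence for $\GL_2(\Q_p)$. In higher rank, eigenvarieties \cite{Che04,Eme06} only account for forms of finite slope.

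An overconvergent form is a highest weight vector in the locally analytic part of completed cohomology. What we really prove (Theorem \ref{thm:hw}) is that, for any quasi-split group and under two standard hypotheses, a non-zero Hecke eigenspace contains highest weight vectors of \emph{all} the weights allowed by its infinitesimal character. This is a $p$-adic counterpart, for Hecke eigenspaces, of Casselman's non-vanishing theorem for $\kn$-homology. The proof also gives a substitute for Coleman families in infinite slope (Theorem \ref{thm:fam}). Each $x$ as above lies in an affinoid family of eigensystems, all overconvergent with a common radius, in which classical points of a fixed level are Zariski dense.

Here is the plan. After stating these results in Section \ref{sec:hw}, we choose a regular nilpotent element in general position with respect to the Borel subgroup, and attach to it characters $\psi$ of deep congruence subgroups. The main step is in Section \ref{sec:fin}: the $\kn$-invariant vectors which become analytic after twisting by $\psi$ are governed by a coherent sheaf on any given affinoid in the generic fiber of the Hecke algebra. This comes from a Schwarz lemma, which turns each Casimir equation into a pencil of approximate equations. An argument of Rodier and the local analyticity of the Hecke action then let us find the support of this sheaf from classical points. The last section treats unitary groups.

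\section{Highest weight vectors}\label{sec:hw}
Let $G$ be a connected quasi-split reductive group over $\Q_p$ which is not a torus. Fix a Borel subgroup $B=TN$. We use the same letters for the groups of $\Q_p$-points, and write $\kg,\kb,\kt,\kn$ for the Lie algebras. Let $W$ be the absolute Weyl group. For each simple ideal $\kg^{(i)}$ of $\kg$, let $\kc_i$ be the center of $\kg^{(i)}\cap\kn$. Then $C_i=\exp\kc_i$ is a normal subgroup of $B$.

Throughout, $L$ is a finite extension of $\Q_p$ splitting $G$, which we enlarge when convenient. Let $V_\lambda$ be the irreducible algebraic representation over $L$ of highest weight $\lambda$. Let $\gamma:Z(\kg)\to S(\kt)$ be the Harish-Chandra map, defined on the center of $U(\kg)$ by $z-\gamma(z)\in U(\kg)\kn$. It identifies $Z(\kg)_L$ with the invariants of the dot action of $W$, and $S(\kt)_L$ is free of rank $|W|$ over $Z(\kg)_L$.

Suppose we are given
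\begin{itemize}
\item an admissible unitary $\Q_p$-Banach representation $\Pi$ of $G$, with unit ball $\Pi^o$;
\item a complete noetherian semi-local $\Z_p$-algebra $R$ with finite residue fields, acting continuously on $\Pi^o$ and commuting with $G$.
\end{itemize}
Let $M=\Hom_{\Z_p}(\Pi^o,\Z_p)$, with the \emph{right} action $(ug)(v)=u(gv)$. For every open compact subgroup $K$, this is an $R[[K]]$-module which is finitely generated over $\Z_p[[K]]$. For a $\Z_p$-algebra map $x:R\to L$, write $\Pi[x]\subseteq\Pi\otimes L$ for the $x$-eigenspace.

Suppose $K$ is uniform with ordered basis $g_1,\ldots,g_d$, and put $b^\alpha=\prod_i(g_i-1)^{\alpha_i}$. For $r\in p^{\Q}$ less than and close to $1$, let $D_r(K)$ be the Banach algebra of series $\sum c_\alpha b^\alpha$ with $|c_\alpha|r^{|\alpha|}\to0$. The distribution algebra $D(K)=\varprojlim D_r(K)$ contains $U(\kg)$. Put $M_r=M\otimes_{\Z_p[[K]]}D_r(K)$. By \cite[Theorem 7.1]{ST03}, the space $\Pi^{\la}$ of locally analytic vectors is dense in $\Pi$, and its dual is $M\otimes_{\Z_p[[K]]}D(K)=\varprojlim M_r$.

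Let $J$ be the radical of $R$. Let $A_k^o$ be the $p$-adic completion of $R[J^k/p]\subseteq R[1/p]$, and put $A_k=A_k^o[1/p]$. The affinoids $\Spm A_k$ exhaust the generic fiber of $\Spf R$, and $R[1/p]$ is dense in $R^{\rig}=\varprojlim A_k$. If $\km_K$ is the maximal ideal of $\Z_p[[K]]$, then $M/M\km_K$ is finite, hence killed by a power of $J$. So a higher power of $J$ acts on $M_r$ with norm $\leq|p|$, and
\begin{equation}\label{eq:pan}
\text{the action of $R$ on $M_r$ extends to $A_k$ for all $k\geq k(r)$.}
\end{equation}
This is the local analyticity of the Hecke action \cite[\S 6]{Pan25} in dual form. In particular $R^{\rig}$ acts on $M\otimes D(K)$. Consider the following hypotheses.
\begin{itemize}
\item[(H1)] $Z(\kg)$ acts on $M\otimes D(K)$ through a $\Q_p$-algebra homomorphism $\chi:Z(\kg)\to R^{\rig}$.
\item[(H2)] $M$ is free over $\Z_p[[K]]$ for sufficiently small $K$.
\end{itemize}

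\begin{exa}
Both hold for $p$-adic automorphic forms on a definite unitary group, as we recall in Section \ref{sec:unitary}. The results of \cite{DPS} give further examples. One is the patched module of \cite{CEGGPS}, if the patching variables are regarded as coming from an auxiliary torus factor of $G$.
\end{exa}

\begin{defn}
Let $\mu\in\kt_L^*$, viewed as a character of $\kb$. A \emph{highest weight vector} of weight $\mu$ is a non-zero $v\in\Pi^{\la}\otimes L$ such that $Xv=\mu(X)v$ for all $X\in\kb$.
\end{defn}

\begin{thm}\label{thm:hw}
Assume {\rm(H1)} and {\rm(H2)}, and suppose $\Pi[x]\neq0$. Then $\Pi[x]$ contains a highest weight vector of weight $\mu$ if and only if $\mu\circ\gamma=x\circ\chi$.
\end{thm}

The condition is clearly necessary. Its sufficiency is contained in the next statement. For $A=A_k$ put
\[\tilde A=A_L\otimes_{Z(\kg)}S(\kt).\]
The points of this affinoid algebra are pairs $(x,\mu)$ with $\mu\circ\gamma=x\circ\chi$.

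\begin{thm}\label{thm:fam}
Assume {\rm(H1)} and {\rm(H2)}. There is a smooth character $\sigma$ of an open compact subgroup $K$ with the following property. Suppose $\Pi[x]\neq0$ and $\mu\circ\gamma=x\circ\chi$, and let $A=A_k$ with $k$ sufficiently large. Then $\tilde A$ acts on
\[H_\lambda=\Hom_K(\sigma\otimes V_\lambda,\Pi\otimes L)\]
for every dominant $\lambda$, with $\kt$ acting by $\lambda$. Let $Y\subseteq\Spm\tilde A$ be the zero locus of the ideal of elements which kill every $H_\lambda$.
\begin{enumerate}
\item The pair $(x,\mu)$ is a point of $Y$.
\item There are an open compact subgroup $K'$ and a smooth character $\psi$ of $K'$, non-trivial on each $C_i\cap K'$, such that the following holds. For every point $(x',\mu')$ of $Y$, there is a highest weight vector $v\in\Pi[x']$ of weight $\mu'$ for which $g\mapsto\psi(g)^{-1}gv$ is analytic on $K'$. In particular $N\cap K'$ acts on $v$ by $\psi$.
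\end{enumerate}
\end{thm}

If $R$ acts semi-simply on the $H_\lambda$, then $Y$ is the Zariski closure of the classical points of type $\sigma$. The proof will be completed in Section \ref{sec:dense}.

\section{Nilpotent pencils}
Identify $\kg$ with $\kg^*$ by a non-degenerate invariant form, so that $\kn^\perp=\kb$. An element is nilpotent if all homogeneous invariant polynomials of positive degree vanish on it. As $G$ is quasi-split, $\kg$ contains a regular nilpotent element $f$. Consider the closed cone
\[\cZ_f=\{v\in\kg_{\overline\Q_p}: v+\tau f\text{ is nilpotent for all }\tau\in\overline\Q_p\}.\]
This is the zero fiber of the Mishchenko-Fomenko system attached to $f$, cf.\ \cite{Mor}. Let $\Fl$ be the variety of Borel subalgebras over $\overline\Q_p$.

\begin{prop}\label{prop:pencil}
The Borel subalgebras $\kb'$ with $\kb'\cap\cZ_f=0$ form a dense open subset of $\Fl$.
\end{prop}

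The proof is an isotropy argument, in the spirit of Laumon's theorem on the global nilpotent cone \cite{Lau88}.

\begin{proof}
Let $S$ be a smooth irreducible variety with maps $\varphi:S\to\Fl$ and $v:S\to\cZ_f$ such that $v(y)\in\varphi(y)$ for all $y$. Since $v(y)$ is nilpotent, it is orthogonal to $\varphi(y)$. The tangent space of $\Fl$ at $\varphi(y)$ is $\kg/\varphi(y)$, so we get a $1$-form $\langle v,d\varphi\rangle$ on $S$. We claim that it is closed. To prove this we may shrink $S$.

First, the form does not depend on $\varphi$. If $\varphi'$ is another choice, we may assume that $(\varphi,\varphi')$ maps $S$ into a single $G$-orbit of $\Fl\times\Fl$. The image of a tangent vector is then of the form $(X\bmod\varphi,\,X\bmod\varphi')$ for a single $X\in\kg_{\overline\Q_p}$, and both forms take the value $\langle v,X\rangle$ on it.

Next, $f+uv$ is nilpotent for all $u$ and regular for $u$ near $0$. A regular nilpotent element lies in a unique Borel subalgebra, which depends on it algebraically. This gives a rational map to $\Fl$ from the $u$-line over the function field of $S$, and it extends to $\mathbb P^1$. After shrinking $S$ we obtain a morphism $S\times\mathbb P^1\to\Fl$, $(y,u)\mapsto\varphi_u(y)$. Here $\varphi_0$ is constant, and $v+u^{-1}f\in\varphi_u$ for all $u\neq0$, including $u=\infty$. Consider the family of $1$-forms on $S$
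\[\omega_u=\langle v+u^{-1}f,\ d_S\varphi_u\rangle,\qquad u\in\mathbb P^1\setminus\{0\}.\]
Since $d_S\varphi_u$ vanishes at $u=0$, the family is regular there as well. Its value is $\omega_0=d\langle f,\dot\varphi\rangle$, where $\dot\varphi=\partial_u\varphi_u|_{u=0}:S\to\kg/\varphi_0$. Being regular on $\mathbb P^1$, the family is constant. Hence $\langle v,d\varphi\rangle=\omega_\infty=\omega_0$ is closed.

Now apply the claim both to $(\varphi,v)$ on $S$ and to $(\varphi,\tau v)$ on $S\times\mathbb G_m$. We get $d\tau\wedge\langle v,d\varphi\rangle=0$, so $\langle v,d\varphi\rangle=0$.

The set in the proposition is open because $\cZ_f$ is a closed cone. If it were empty, the variety of pairs $(\kb',v)$ with $0\neq v\in\kb'\cap\cZ_f$ would surject onto $\Fl$. Spreading out a closed point of its generic fiber, we would find $(S,\varphi,v)$ with $\varphi$ \'etale and $v$ nowhere zero. Then $\langle v,d\varphi\rangle\neq0$, a contradiction.
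\end{proof}

The group $G(\Q_p)$ is Zariski dense in $G$, and the conjugates of $\kc_i$ span $\kg^{(i)}$. So after conjugating $f$ we may assume, for the rest of the paper, that
\begin{equation}\label{eq:generic}
\kb_{\overline\Q_p}\cap\cZ_f=0,\qquad f(\kc_i)\neq0\ \text{ for all }i.
\end{equation}

\begin{rem}
The usual Whittaker position does not satisfy \eqref{eq:generic} in general. For $\GL_3$ and $f=E_{21}+E_{32}$, the upper triangular matrix $E_{12}-E_{23}$ lies in $\cZ_f$. This is why we do not imitate the Kirillov model of $\GL_2$ directly.
\end{rem}

\section{A result of Rodier}
A Jacobson-Morozov cocharacter $\eta:\mathbb G_m\to G$ gives a grading $\kg=\bigoplus\kg_i$ with $f\in\kg_{-2}$. Only even $i$ occur, since $f$ is regular. As a linear form, $f$ vanishes on $\kg_i$ for $i\neq2$. For $i>0$, the pairing $f([\cdot,\cdot])$ on $\kg_i\times\kg_{2-i}$ has trivial left kernel. Choose lattices $\cL_i\subseteq\kg_i$ for $i\leq0$, and define
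\[\cL_i=\{X'\in\kg_i: f([X',\cL_{2-i}])\subseteq\Z_p\}\quad(i>0),\qquad \cL=\bigoplus_i\cL_i.\]
After rescaling $\cL_0$ we have $f(\cL)=\Z_p$. For large $l$, the group $K_l=\exp(p^l\cL)$ is uniform.

Fix an isomorphism $\Psi:\Q_p/\Z_p\cong\mu_{p^\infty}$. Write $X=X_++X_-$ according to $\kg=\kg_{>0}\oplus\kg_{\leq0}$, and put
\[Q(X)=f(X)+\tfrac12f([X_+,X_-]),\qquad \sigma_l(\exp X)=\Psi(p^{-2l}Q(X))\quad(X\in p^l\cL).\]
Below, $O(p^j)$ denotes a quantity of size at most $c|p^j|$, with $c$ independent of $l$. For $X,X'\in p^l\cL$, the Campbell-Hausdorff formula gives
\[Q(\log(e^Xe^{X'}))-Q(X)-Q(X')=f([X_+,X'_-])+O(p^{3l}).\]
This lies in $p^{2l}\Z_p$ for large $l$, and then $\sigma_l$ is a character of $K_l$. On $K_{l+1}$ it is given by $\exp X\mapsto\Psi(p^{-2l}f(X))$.

The next lemma goes back to Rodier \cite{Rod75}. For adapted lattices and for $p=2$, compare \cite{MW87,Var14}. We give the proof because we need $l_0$ to be independent of $\pi$.

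\begin{lem}\label{lem:rodier}
There is an $l_0$ such that for all $l\geq l_0$ and all smooth representations $\pi$ of $G$ over $L\supseteq\mu_{p^{l+1}}$, there is an injection of eigenspaces $\pi^{K_l,\sigma_l}\hookrightarrow\pi^{K_{l+1},\sigma_{l+1}}$, functorial in $\pi$.
\end{lem}

\begin{proof}
Let $I=\eta(p)^{-1}K_{l+1}\eta(p)=\exp(\bigoplus p^{l+1-i}\cL_i)$. Since $Q$ has weight $2$ for $\eta$, the character $\sigma'$ of $I$ obtained from $\sigma_{l+1}$ is again given by $\Psi(p^{-2l}Q(X))$. We have $I=I^+I^-$, where the factors correspond to $i>0$ and $i\leq0$, and $I^-\subseteq K_l$. For $v\in\pi^{K_l,\sigma_l}$ put
\[v'=\int_I\sigma'(g)^{-1}gv\,dg=\int_{I^+}\sigma'(u)^{-1}uv\,du.\]
Then $\eta(p)v'\in\pi^{K_{l+1},\sigma_{l+1}}$. It suffices to show that the projection of $v'$ to $\pi^{K_l,\sigma_l}$ is $\mathrm{vol}(I^+\cap K_l)\,v$.

For large $l$ the group $I^+$ normalizes $K_l$. So we must check that no $u=\exp X'\in I^+\setminus K_l$ fixes $\sigma_l$. Some component $X'_i$ is not in $p^l\cL_i$. Hence there is $X\in p^l\cL_{2-i}$ with $f([X'_i,X])\notin p^{2l}\Z_p$. Then $Q(X)=0$, whereas
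\[Q(\Ad(u)X)=f([X'_i,X])+O(p^{3l})\notin p^{2l}\Z_p.\qedhere\]
\end{proof}

\section{A Schwarz lemma}\label{sec:fin}
In this section we assume only (H1). Fix $A=A_k$, normed so that its unit ball is $A^o=A^o_k$. Note that $A^o$ is $p$-torsion free and that $A^o/p$ is noetherian.

Choose a basis $X_1,\ldots,X_d$ of $\cL$ with $f(X_1)=1$ and $f(X_i)=0$ for $i>1$. Let $P_j$ be homogeneous generators of $S(\kg)^G$, of degrees $d_j\geq1$. We scale them so that their symmetrizations $\tilde P_j$, which are homogeneous non-commutative polynomials in $d$ variables, have coefficients in $\Z_p$. Then $z_j=\tilde P_j(X_1,\ldots,X_d)$ lies in $Z(\kg)$.

Let $\Sigma\subset p\Z_p$ be a finite set with more than $\max d_j$ elements. Let $\mathfrak a\subseteq\Z_p[X_1,\ldots,X_d]$ be the ideal generated by $\kn\cap\cL$ and by all $P_j(X_1-\tau,X_2,\ldots,X_d)$ with $\tau\in\Sigma$. Its zero locus over $\overline\Q_p$ is $\kb_{\overline\Q_p}\cap\cZ_f=0$. By the Nullstellensatz and \eqref{eq:generic}, there are $m,k_0\geq1$ such that
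\begin{equation}\label{eq:null}
p^{m-1}(X_1,\ldots,X_d)^{k_0}\subseteq\mathfrak a,\qquad f(\kc_i\cap\cL)\not\subseteq p^{m-1}\Z_p\ \text{ for all }i.
\end{equation}
Fix $s\geq\max(l_0,m+2)$ with $[p^s\cL,\cL]\subseteq p^{m+1}\cL$. Put $H=K_s$ and $g_i=\exp(p^sX_i)$. Then $H$ acts trivially on $\cL/p^{m+1}$, and every commutator in $H$ is a $p^{m+1}$-th power in $H$.

The last parameter is a large integer $\nu\geq2$ such that $s+\nu+m$ is even, say equal to $2l$. Let $\psi$ be the restriction of $\sigma_l$ to $K_{s+\nu}=H^{p^\nu}$, so that
\[\psi(\exp X)=\Psi(p^{-s-\nu-m}f(X)).\]
It is normalized by $H$. By \eqref{eq:null} it is non-trivial on each $C_i\cap K'$, where $K'=K_{s+\nu+1}$. Put $\zeta=\Psi(p^{-\nu-m})$, which we assume lies in $L$. Then $\psi(g_1^{p^\nu})=\zeta^{p^\nu}$, and $\psi(g_i^{p^\nu})=1$ for $i>1$.

We are going to complete $\Lambda=A^o[[H]]$ around $(g_1,\ldots,g_d)=(\zeta,1,\ldots,1)$. It is essential to let $\zeta$ vary first. So let $\Lambda'=\Lambda[[t]]$ with $t$ central, and put
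\[q=1+t,\qquad \beta_1=q^{-1}g_1-1,\qquad \beta_i=g_i-1\quad(i>1).\]
Then $\Lambda'=A^o[[q^{\Z_p}\times H]]$, and each of its elements has a unique expansion $\sum c_{j,\alpha}t^j\beta^\alpha$ in ordered monomials, with $c_{j,\alpha}\in A^o$. Let $h=(p-1)p^{m-1}$ and $e=hp^\nu$. Give $t,\beta_i,p$ the weights $1,h,e$ respectively, and let $\deg$ denote the least weight of a term in the expansion.

\begin{lem}
The function $\deg$ defines a complete ring filtration on $\Lambda'$. The graded ring is the commutative polynomial ring $(A^o/p)[\bar p,t,\beta_1,\ldots,\beta_d]$, where $\bar p$ is the symbol of $p$.
\end{lem}

\begin{proof}
Let $\Fil^j$ be the closed $A^o$-span of all words in $p,t,\beta_i$ of weight $\geq j$. This is a ring filtration, and $H\subseteq1+\Fil^1$. A $p^{m+1}$-th power in $H$ therefore lies in $1+\Fil^{\min(e,p^{m+1})}\subseteq1+\Fil^{2h+1}$. Hence $[\beta_i,\beta_{i'}]\in\Fil^{2h+1}$, and any word can be put in order modulo a higher step of the filtration. By successive approximation, $\Fil^j=\{\deg\geq j\}$. The rest follows from the uniqueness of expansions.
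\end{proof}

Let $\cD'$ be the completion of $\Lambda'[1/p]$ for the norm $p^{-\deg/e}$, with scalars extended to $L$. Thus $|t|=|\zeta-1|$ and $|\beta_i|=r_\nu:=p^{-1/p^\nu}$. Let
\[\cD=\cD'/(q-\zeta)=\Bigl\{\sum c_\alpha\beta^\alpha:\ c_\alpha\in A_L,\ |c_\alpha|r_\nu^{|\alpha|}\to0\Bigr\},\]
where now $\beta_1=\zeta^{-1}g_1-1$. Since $|g_i-1|<1$, there are continuous homomorphisms $D(H)\to\cD'\to\cD$.

Let $M_A$ be the quotient of $M\otimes_{R[[H]]}\Lambda$ by its $p$-power torsion. Generators of $M$ over $\Z_p[[H]]$ give a presentation $M_A=\Lambda^a/\cN$, which does not depend on $\nu$. Define
\[\cM'=(\cD')^a/\overline{\cN\cD'},\qquad \cM=\cD^a/\overline{\cN\cD},\qquad \cF=\cM/\overline{\cM\kn},\]
with the quotient norms. The natural map $M\otimes D(H)\to\cM'$ is continuous and $R$-linear, hence $R^{\rig}$-linear. So for $z\in Z(\kg)$, the central element $z-\chi(z)$ of $\cD'$ kills the generators of $\cM'$. It therefore kills $\cM'$ and $\cM$. As $\kb$ normalizes $\kn$, the algebra $S(\kt)$ acts on $\cF$, and $z$ acts there as $\gamma(z)$. Thus $\cF$ is an $\tilde A$-module.

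\begin{thm}\label{thm:fin}
If $\nu$ is sufficiently large, then $\cF$ is a finitely generated $A_L$-module.
\end{thm}

\begin{rem}
This resembles Kostant's finiteness theorem for Whittaker vectors of real groups \cite{Kos78}. The principle that a Casimir equation on an Iwasawa module forces further equations is also behind Sorgdrager's bound on the Gelfand-Kirillov dimension for $\GL_2$ \cite{Sor}. Here we need such equations modulo $p^m$, because Proposition \ref{prop:pencil} is a statement in characteristic zero.
\end{rem}

\begin{cor}\label{cor:supp}
Let $\nu$ be as in Theorem \ref{thm:fin}, and let $(x',\mu')$ be a point of $\Spm\tilde A$ at which the annihilator of $\cF$ vanishes. Then $\Pi[x']$ contains a highest weight vector $v$ of weight $\mu'$ such that $g\mapsto\psi(g)^{-1}gv$ is analytic on $K'$.
\end{cor}

\begin{proof}
Let $L'$ be the residue field of the point. The fiber of $\cF$ is non-zero by Nakayama's lemma, and submodules of a finite Banach $A_L$-module are closed. Hence there is a non-zero continuous functional $\ell:\cM\to L'$ on which $A_L$ acts by $x'$ and $\kb$ acts by $\mu'$. Its restriction to the compact module $M$ is continuous, so it is evaluation at some $v\in\Pi[x']$. This vector is non-zero because $M$ spans a dense $A_L$-submodule of $\cM$.

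The homomorphism $K_{s+\nu}\to\cD^\times$, $g\mapsto\psi(g)^{-1}g$, sends the generator $g_i^{p^\nu}$ to $(1+\beta_i)^{p^\nu}\in1+p\cD^o$. So it sends $K'$ into $1+p^2\cD^o$. Taking logarithms gives $\psi(g)^{-1}g=\sum X^j/j!$ in $\cD$ for $g=\exp X\in K'$, with $X\in p^2\cD^o$. Therefore
\[u(\psi(g)^{-1}gv)=\sum_j\ell(uX^j)/j!\]
uniformly in $u\in M$. This proves the analyticity, and shows that $\kb$ acts on $v$ by $\mu'$.
\end{proof}

To prove the theorem, we view an element of $\cM'$ as a bounded analytic function of $q$. We will show that if it vanishes at all conjugates of $\zeta$, then it is small near $\zeta$. Let $\Phi\in\Z[q]$ be the $p^{\nu+m}$-th cyclotomic polynomial.

\begin{lem}\label{lem:iso}
If $\nu$ is sufficiently large, multiplication by $\Phi/p$ preserves the norm of $\cM'$.
\end{lem}

\begin{proof}
Let $\cN'=\cN[[t]]$. The module $M'=(\Lambda')^a/\cN'=M_A[[t]]$ is $p$-torsion free, so $\cN'/p\subseteq(\Lambda'/p)^a$. The point is that the filtration on $\Lambda'/p$ does not depend on $\nu$. Its graded ring is noetherian. Choose $w_1,\ldots,w_c\in\cN'$ whose reductions $\bar w_i$ are non-zero and have symbols generating $\gr(\cN'/p)$. Take $\nu$ so large that $e>\deg\bar w_i$ for all $i$. Then $w_i$ and $\bar w_i$ have the same degree and the same symbol.

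Let $w\in\cN'$. By completeness, $\bar w=\sum\bar w_i\bar c_i$ with $\deg\bar w_i+\deg\bar c_i\geq\deg w$. Lift each $\bar c_i$ to an element $c_i$ of the same degree. Then $w-\sum w_ic_i=pw'$, where $w'\in\cN'$ and $\deg w'\geq\deg w-e$. Repeating this, we get $w=\sum w_ic_i'$ with $\deg w_i+\deg c'_i\geq\deg w$. So the symbols of the $w_i$ generate $\gr\cN'$. They do not involve $\bar p$. Hence, for the quotient filtrations,
\[\gr M'=\gr(M'/p)[\bar p].\]

Now $\Phi$ is an Eisenstein polynomial in $t$ of degree $e$ with constant term $p$. Its symbol is $t^e+\bar p$. Both $\bar p$ and $t^e+\bar p$ are monic in $\bar p$, so they are non-zero-divisors on $\gr M'$. It follows that $p$ and $\Phi$ both multiply the quotient norm of $M'$ by exactly $|p|$. We conclude by inverting $p$, completing and extending scalars.
\end{proof}

Put $\xi'_i=p^{\nu-1}\log(1+\beta_i)\in\cD'$. The term of degree $j$ in this series has valuation $\nu-1+j/p^\nu-v_p(j)\geq0$, with equality for $j=p^\nu$. Hence $|\xi'_i|\leq1$. The image of $\xi_i'$ in $\cD$ is $\xi_i=\epsilon X_i$, where $\epsilon=p^{s+\nu-1}$.

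\begin{prop}\label{prop:schwarz}
If $\nu$ is sufficiently large, then $\tilde P_j(\xi_1-\tau,\xi_2,\ldots,\xi_d)$ acts on $\cM$ with norm $\leq|p^m|$ for all $j$ and all $\tau\in\Sigma$.
\end{prop}

\begin{proof}
Take $\nu$ so large that Lemma \ref{lem:iso} holds and $|\epsilon^{d_j}\chi(z_j)|\leq|p^m|$ in $A$. Consider
\[\Theta=\tilde P_j(\xi'_1,\ldots,\xi'_d)-\epsilon^{d_j}\chi(z_j)\in\cD',\]
which has norm $\leq1$. In $\cD'$ we have $\xi_1'=\epsilon X_1-p^{\nu-1}\log q$, and $\xi'_i=\epsilon X_i$ for $i>1$. Moreover $\log q$ is divisible by $\Phi$. Thus $\Theta\equiv\epsilon^{d_j}(z_j-\chi(z_j))$ modulo $\Phi\cD'$, and so $\cM'\Theta\subseteq\Phi\cM'$. By Lemma \ref{lem:iso}, every $u\in\cM'$ with $|u|\leq1$ satisfies
\begin{equation}\label{eq:schwarz}
u\Theta=(\Phi/p)\,u'\quad\text{for some $u'$ with }|u'|\leq1.
\end{equation}

Enlarging $L$, choose $q_\tau\in L$ with $(q_\tau/\zeta)^{p^\nu}=\exp(p\tau)$. Then $|q_\tau-\zeta|\leq r_\nu\leq|\zeta-1|$. So replacing $\beta_1$ by $q_\tau^{-1}g_1-1$ does not change the Gauss norm of $\cD$. Consequently $q\mapsto q_\tau$ defines a homomorphism $\cD'\to\cD$ which is the identity on $\Lambda$ and maps the unit ball onto the unit ball. The induced map $\cM'\to\cM$ is also surjective on unit balls. The homomorphism sends $\xi'_1$ to $\xi_1-\tau$, and it sends $\Phi$ to
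\[\Phi(q_\tau)=\frac{\exp(p^{m+1}\tau)-1}{\Psi(1/p)\exp(p^m\tau)-1}.\]
The numerator has valuation $\geq m+2$, and the denominator has valuation $1/(p-1)\leq1$. Hence $|\Phi(q_\tau)/p|\leq|p^m|$. The proposition follows by specializing \eqref{eq:schwarz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Let $\cM^o$ be the unit ball of $\cM$. By the choice of $s$, the $\xi_i$ commute modulo $p^m\cD^o$. So the commutative ring $A^o[X_1,\ldots,X_d]$ acts on $\cM^o/p^m$ by $X_i\mapsto\xi_i$.

This module is finitely generated. Indeed, let $\varpi$ be a uniformizer of $L$ and put $y_i=\beta_i/(\zeta-1)^h$. Then $\cD^o/\varpi$ is the polynomial ring in the $y_i$ over $A^o\otimes\cO_L/\varpi$. The image of $\xi_i$ is a non-constant polynomial in $y_i$ with coefficients in $\cO_L/\varpi$. Hence $\cD^o/\varpi$ is finite over $A^o[X_1,\ldots,X_d]$, and we conclude by filtering by powers of $\varpi$.

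Let $\cF^o$ be the image of $\cM^o$ in $\cF$. By \eqref{eq:null} and Proposition \ref{prop:schwarz}, for $|\alpha|\geq k_0$ we have
\[p^{m-1}\cM^o\xi^\alpha\subseteq\cM\kn+p^m\cM^o.\]
Dividing by $p^{m-1}$, we see that $\cM^o\xi^\alpha$ maps into $p\cF^o$. Therefore $\cF^o/p$ is a finitely generated $A^o$-module. As $A^o$ is $p$-adically complete and $\cF^o$ is separated, $\cF^o$ is finitely generated too.
\end{proof}

\section{Density of classical points}\label{sec:dense}
Let $K=K_{l_0}$ and $\sigma=\sigma_{l_0}$. Let $\sC=L\langle t_1,\ldots,t_d\rangle$ be the algebra of analytic functions on $K$ in the coordinates $\prod_i\exp(t_ip^{l_0}X_i)$. Let $\bar NTN$ be the big cell of $G$. We view $\lambda\in X^*(T)$ and $\phi\in\cO(\bar N)_L$ as functions on it through the two projections. Increasing $l_0$ if necessary, we may assume the following.
\begin{itemize}
\item Regular functions on the big cell restrict to elements of $\sC$.
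\item The characters $\lambda$ lie in $1+p\sC^o$. In particular the map $X^*(T)\to\sC$ is continuous for the $p$-adic topology.
\item $\cO(G)_L$ is dense in $\sC$.
\end{itemize}
For the last point, take regular functions on $G$ which vanish at $1$ and have differentials dual to the $X_i$. After division by $p^{l_0}$ they are congruent to the $t_i$ modulo $p$, once $l_0$ is large.

For $r$ close enough to $1$, each $\delta\in D_r(K)_L$ defines a continuous functional $F\mapsto\delta(\sigma F)$ on $\sC$. In particular $D_r(K)$ acts on all $\sigma\otimes V_\lambda$. Put $\zeta_i=\sigma(\exp(p^{l_0}X_i))$, and assume also that $r>\max|\zeta_i-1|$. Then this functional determines $\delta=\sum c_\alpha b^\alpha$. Indeed, its values on the polynomials $\prod\binom{t_i}{\alpha_i}$ are, up to units, the Taylor coefficients of the power series $\sum c_\alpha b^\alpha$ at the point $(\zeta_i-1)_i$. We only consider such $r$.

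Fix a basis $h_1=1,h_2,\ldots,h_{|W|}$ of $S(\kt)_L$ over $Z(\kg)_L$. The next lemma is the reason why all weights in a Weyl orbit occur. It is an analytic form of Duflo's theorem on annihilators of Verma modules; compare \cite{AW14}.

\begin{lem}\label{lem:dense}
Let $\delta_j\in D_r(K)_L$. If $\sum_jh_j(\lambda)\delta_j$ kills $\sigma\otimes V_\lambda$ for every dominant $\lambda$, then all $\delta_j$ are zero.
\end{lem}

\begin{proof}
For $\phi\in\cO(\bar N)_L$ and $u\in U(\kg)$, let $F_{\phi,u,\lambda}\in\sC$ be the right derivative of $\phi\cdot\lambda$ by $u$. It is the product of $\lambda$ with a polynomial in $d\lambda$ whose coefficients are regular on the big cell. So it is $p$-adically continuous in $\lambda$. Let $\sC_\lambda$ be the span of these functions for fixed $\lambda$. The functions $\phi\cdot\lambda$ form the restricted dual of the Verma module of highest weight $\lambda$, and $\sC_\lambda$ is the space of matrix coefficients of that Verma module. If $\lambda$ is dominant, the Verma module has $V_\lambda$ as a quotient and contains the Verma module of highest weight $w\cdot\lambda$ for each $w\in W$. In that case $\sC_\lambda$ contains the matrix coefficients of $V_\lambda$, and also every $\sC_{w\cdot\lambda}$.

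Write $\delta_\lambda=\sum h_j(\lambda)\delta_j$, and fix $\phi$ and $u$. If $\lambda$ is sufficiently dominant, then $\phi\cdot\lambda$ extends to $G$, and $F_{\phi,u,\lambda}$ is a matrix coefficient of $V_\lambda$. For such $\lambda$ we have $\delta_\lambda(\sigma F_{\phi,u,\lambda})=0$. These $\lambda$ are $p$-adically dense in $X^*(T)$. Hence $\delta_\lambda$ kills $\sigma\sC_\lambda$ for all $\lambda$.

It follows that $\delta_\lambda$ kills $\sigma\sC_{w\cdot\lambda}$ for dominant $\lambda$, and then for all $\lambda$ by continuity. Equivalently, $\delta_{w\cdot\lambda}$ kills $\sigma\sC_\lambda$ for all $w$ and $\lambda$. For dominant $\lambda$ the weights $w\cdot\lambda$ are distinct, so the matrix $(h_j(w\cdot\lambda))_{j,w}$ is invertible. Hence each $\delta_j$ kills $\sigma\sC_\lambda$. It therefore kills $\sigma\cO(G)_L$, and by density it kills $\sigma\sC$. Thus $\delta_j=0$.
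\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fam}]
Take $l_0$ so large that in addition $M$ is free over $\Z_p[[K]]$. The admissible representation $\Pi[x]$ has a non-zero locally analytic vector. For $r$ close to $1$, this vector defines a non-zero continuous functional on $M_r$ on which $R$ acts by $x$. Fix such an $r$, and let $A=A_k$ with $k\geq k(r)$ as in \eqref{eq:pan}. Then $x$ extends to $A$. Also $A$ acts on the finite-dimensional spaces
\[H_\lambda^*=M_r\otimes_{D_r(K)}(\sigma\otimes V_\lambda).\]
By (H1) this extends to an action of $\tilde A$ in which $\kt$ acts by $\lambda$.

(1) Suppose $\sum a_j\otimes h_j\in\tilde A$ kills every $H_\lambda$. Since $M_r$ is free, each $a_j\in A_L$ acts on $M_r\otimes L$ by a matrix over $D_r(K)_L$. Lemma \ref{lem:dense}, applied to each entry, shows that these matrices vanish. Hence $x(a_j)=0$ for all $j$, and $(x,\mu)\in Y$.

(2) Apply Section \ref{sec:fin} to $A$, with $\nu$ sufficiently large. By Corollary \ref{cor:supp}, it is enough to show that each $H_\lambda^*$ is a quotient of the $\tilde A$-module $\cF$.

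The space $\pi=\Hom_\kg(V_\lambda,\Pi^{\la}\otimes L)$ is a smooth representation of $G$, and $H_\lambda=\pi^{K,\sigma}$. Iterating Lemma \ref{lem:rodier} gives an $R$-linear injection
\[\iota:H_\lambda\hookrightarrow\pi^{K_l,\sigma_l}\subseteq\pi^{K_{s+\nu},\psi}.\]
Let $E$ be the span of the $H$-translates of its image. It is finite-dimensional, and $K_{s+\nu}$ acts on it by $\psi$. The action of $R\otimes L$ on $E$ factors through its image in $\End(H_\lambda)$, which is also the image of $A_L$. So $A_L$ acts continuously on $E$, commuting with $H$.

On $E\otimes V_\lambda$, the operator $(1+\beta_i)^{p^\nu}$ acts as $1\otimes g_i^{p^\nu}$, where $\beta_1=\zeta^{-1}g_1-1$. The eigenvalues of $g_i^{p^\nu}$ on $V_\lambda$ are $\equiv1$ modulo $p^2$. Indeed, this holds on one faithful representation because $\nu$ is large, and hence on all algebraic representations. So the eigenvalues of $\beta_i$ have absolute value $<r_\nu$, and $E\otimes V_\lambda$ is a continuous left $\cD$-module.

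Evaluation $E\otimes V_\lambda\to\Pi\otimes L$ gives an $R[[H]]$-linear map $M\to(E\otimes V_\lambda)^*$. By the above it extends to a continuous $\cD$-linear map $\cM\to(E\otimes V_\lambda)^*$. Let $v_\lambda\in V_\lambda$ be a highest weight vector. Restricting functionals to $\iota(H_\lambda)\otimes v_\lambda$, we get an $\tilde A$-linear map $\cF\to H_\lambda^*$. It is surjective, because a non-zero element of $\pi$ does not vanish on $v_\lambda$.
\end{proof}

\section{Overconvergent forms on unitary groups}\label{sec:unitary}
Let $F/F^+$ be a CM extension which is unramified at the finite places and split above $p$. Let $\mathbf U/F^+$ be a unitary group for $F/F^+$ in $n\geq2$ variables, compact at infinity and quasi-split at the finite places. The conditions away from $p$ serve only to quote the existence of Galois representations. Choosing a place of $F$ above each $v|p$, we identify
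\[G=\mathbf U(F^+\otimes\Q_p)=\prod_{v|p}\GL_n(F^+_v).\]
Let $B=TN$ be upper triangular. Let $T_0$, $N_0$ and $Z_0$ be the integral points of $T$, of $N$ and of the center. The groups $C_i$ are now the root groups of the upper right corners. Fix a tame level $K^p$. The space of $p$-adic automorphic forms is
\[\Pi=\mathscr C^0\bigl(\mathbf U(F^+)\backslash\mathbf U(\mathbb A_{F^+,f})/K^p,\ \Q_p\bigr).\]
A small enough $K$ acts freely on the double quotient, with finitely many orbits. So (H2) holds.

Let $\T$ be the $\Z_p$-algebra topologically generated by $Z_0$ and by the spherical Hecke operators at the split places outside a finite set. It carries a continuous $n$-dimensional determinant, in the sense of \cite{Che14}, which interpolates the Galois representations of classical eigenforms. Hence it is a noetherian semi-local ring; see \cite[\S 9.9]{DPS} and \cite{PQ}. Each $x:\T\to L$ has a semi-simple Galois representation $\rho_x$ and a central character $x|_{Z_0}$. We say that $x$ comes from a \emph{$p$-adic eigenform} if $\Pi[x]\neq0$.

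Let $\tau$ run over the embeddings $F_v^+\to L$ for $v|p$. We normalize $\rho_x$, up to a dual and a Tate twist, so that its $\tau$-Hodge-Tate weights are $\lambda_{\tau,i}+n-i$ whenever $\Hom_\kg(V_\lambda,\Pi[x]^{\la})\neq0$. By \cite[Theorem 1.1]{PQ}, Sen polynomials vary analytically in families of pseudocharacters. This gives a homomorphism $\chi:Z(\kg)\to\T^{\rig}$ such that $\mu\circ\gamma=x\circ\chi$ if and only if the $\tau$-Hodge-Tate-Sen weights of $\rho_x$ are $\mu_{\tau,i}+n-i$ for all $\tau$.

Hypothesis (H1) holds for this $\chi$, by the argument of \cite{DPS,PQ}. Indeed, $\T$ acts semi-simply on the spaces $H_\lambda$ of classical forms, so $z-\chi(z)$ kills all of them. By Lemma \ref{lem:dense} it then kills $M_r$ for all $r$ close to $1$.

A \emph{$p$-adic weight} is a continuous character $\kappa:T_0\to L^\times$. The space of overconvergent forms of weight $\kappa$ and tame level $K^p$ is
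\[S_\kappa^\dagger=\{v\in\Pi^{\la}\otimes L:\ tu\cdot v=\kappa(t)v\ \text{ for all }t\in T_0,\ u\in N_0\}.\]
By Frobenius reciprocity, and up to sign conventions, this is the space of automorphic forms with values in a locally analytic induction to the Iwahori subgroup, as in \cite{Che04,Loe11}. Let $\omega\in T$ be $\mathrm{diag}(p^{n-1},\ldots,p,1)$ at every place. Then $U_p=\sum_{u\in N_0/\omega N_0\omega^{-1}}u\omega$ acts on $S^\dagger_\kappa$.

\begin{cor}\label{cor:main}
Suppose $\Pi[x]\neq0$, and let $\mu=d\kappa$. Then $x$ occurs in $S_\kappa^\dagger$ if and only if $\kappa|_{Z_0}=x|_{Z_0}$ and, for every $\tau$, the $\tau$-Hodge-Tate-Sen weights of $\rho_x$ are $\mu_{\tau,i}+n-i$. In this case $x$ occurs in the kernel of $U_p$.
\end{cor}

\begin{proof}
The conditions are necessary by (H1). Assume that they hold, and extend $\kappa$ to a character of $T$. Consider the locally analytic vectors of $\Pi[x]$ on which $\kb$ acts by $\mu$. After twisting by $\kappa^{-1}$ they form a smooth representation of $B$, trivial on $Z_0$. Extend its scalars to $\overline\Q_p$. Let $V$ be the subrepresentation of vectors whose image in the $C_i$-coinvariants is zero for every $i$. It is non-zero by Theorem \ref{thm:fam}. We claim that $V^{T_0}\neq0$.

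First, no non-zero vector of $V$ is fixed by a simple root group $N_\alpha$. Such a vector is also fixed by an open subgroup of $N$. Taking commutators, it is fixed by the whole group $C_i$ in the same factor. Since it vanishes in the $C_i$-coinvariants, it is zero.

Now let $w\in V$ be an eigenvector of $T_0$, with character $\theta$. Let $\alpha:T_0\to\cO_v^\times$ be a simple root, where $\cO_v$ is the ring of integers of $F_v^+$. Let $\varepsilon$ be a smooth character of $\cO_v^\times$. We show that $\theta'=\theta\cdot(\varepsilon\circ\alpha)$ also occurs in $V$. Choose a fractional ideal $\mathfrak f\subset F_v^+=N_\alpha$ which does not fix $w$. For each $j\geq0$ there is a character $\phi$ of $p^{-j}\mathfrak f$, non-trivial on $\mathfrak f$, such that the $\phi$-component $w_\phi$ of $w$ is non-zero. The stabilizer $T_\phi\subseteq T_0$ of $\phi$ lies in $\alpha^{-1}(1+p^j\cO_v)$ and acts on $w_\phi$ by $\theta$. For large $j$ we have $\theta=\theta'$ on $T_\phi$. Then
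\[\sum_{t\in T_0/T_\phi}\theta'(t)^{-1}tw_\phi\]
is a $\theta'$-eigenvector. It is non-zero because its terms belong to distinct characters of $p^{-j}\mathfrak f$. The simple roots identify $T_0/Z_0$ with a product of groups $\cO_v^\times$. So after finitely many steps we reach the trivial character, which proves the claim.

Take $0\neq w\in V^{T_0}$. Replacing $w$ by $\omega^{-j}w$ for large $j$, we may assume that it is fixed by $N_0$. It is then an $x$-eigenvector in $S^\dagger_\kappa\otimes_L\overline\Q_p$. The vector $U_p^jw$ is a multiple of $\omega^j\int_{\omega^{-j}N_0\omega^j}uw\,du$. This is zero for large $j$, because $w$ vanishes in the $N$-coinvariants. The last non-zero $U_p^jw$ is an $x$-eigenvector killed by $U_p$. All the conditions imposed on it are $L$-linear, so such a vector exists over $L$.
\end{proof}

\begin{rem}
The corollary concerns those points of $\Spec\T[1/p]$ which come from $p$-adic eigenforms. We do not address whether every closed point does. Theorem \ref{thm:fam} shows that this is so on the Zariski closure of the classical points of type $\sigma$ in each large affinoid $\Spm A_k$.
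\end{rem}

\begin{rem}
Let $\mathbf G/\Q$ be any connected reductive group which is compact at infinity and quasi-split at $p$. If its Hecke algebra is noetherian, then (H1) is the analogue of Gouv\^ea's conjecture for $\mathbf G$, stated in families. By Theorem \ref{thm:hw}, this conjecture implies its own converse, with the weight prescribed up to a character of finite order.
\end{rem}

\end{document}
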